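\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tcl}{\operatorname{tcl}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The transience class of the Abelian Sandpile Model]{The transience class of the Abelian Sandpile Model on the grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The transience class of a sandpile is the largest number of grains that can be added to the empty configuration without making it recurrent. Babai and Gorodezky raised the problem of estimating it on the $n\times n$ grid, where it is known to lie between constant multiples of $n^4$ and $n^4\log^4n$.

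We show that it is asymptotic to $Cn^4\log n$ and find the constant $C\approx0.4065$ in closed form. In each dimension $d\geq3$ we show that it is asymptotic to a constant times $n^{3d-2}$.

The proofs compare the odometer to the Green function of a killed random walk. In the plane the error in this comparison is itself of leading order. We compute it from a self-similar solution of the continuum sandpile equation in a quadrant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the \emph{Abelian Sandpile Model} (ASM) on the grid $Q_n=\{1,\dots,n\}^d$, each site holds a nonnegative number of grains. A site with $2d$ or more grains \emph{topples} and passes one grain to each of its neighbors in $\Z^d$. Grains which leave $Q_n$ are lost. Every configuration becomes \emph{stable} after finitely many topplings, and the outcome, its \emph{stabilization}, is independent of their order. The model is due to Bak, Tang and Wiesenfeld \cite{BTW} and its algebraic theory to Dhar \cite{Dhar}. We refer to \cite{HLMPPW} for background.

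A stable configuration is \emph{recurrent} if it can be reached from every stable configuration by adding grains and stabilizing, and \emph{transient} otherwise. Once the sandpile is recurrent it stays recurrent, and this is the regime in which it exhibits self-organized criticality. The \emph{transience class} measures how long it can take to get there:
\[
\tcl(Q_n)=\max\bigl\{|f| : f\colon Q_n\to\Z_{\geq0}\text{ has a transient stabilization}\bigr\},
\]
where $|f|=\sum_xf(x)$.

The problem of determining the growth of $\tcl(Q_n)$ goes back to Babai and Gorodezky \cite{BG}, who proved the bound $O(n^{30})$ for $d=2$. Choure and Vishwanathan \cite{CV} brought in harmonic functions and obtained $\Omega(n^3)$ and $O(n^7)$. To our knowledge the best bounds are those of Durfee, Fahrbach, Gao and Xiao \cite{DFGX}:
\begin{align*}
cn^4&\leq\tcl(Q_n)\leq Cn^4\log^4n &&\text{for } d=2,\\
cn^{3d-2}&\leq\tcl(Q_n)\leq Cn^{3d-2}\log^{d+2}n &&\text{for } d\geq3.
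\end{align*}

In this paper we close both gaps. Our first main result shows that in the plane neither bound has the correct order, and it gives the exact asymptotics.

\begin{thm}\label{thm:main}
Let $d=2$ and let $\Lambda$ be the real root of
\[4\Lambda^3-11\Lambda^2+10\Lambda-7=0.\]
As $n\to\infty$ we have
\[
\tcl(Q_n)=\left(\frac{256\pi^3}{\Gamma(1/4)^8\log\Lambda}+o(1)\right)n^4\log n .
\]
\end{thm}

\begin{remark}
Numerically $\Lambda\approx1.9232$ and the constant is about $0.4065$. The maximum is attained asymptotically by placing all the grains in one corner. The gamma factor comes from the chance that a random walk travels to the opposite corner. The number $\Lambda$ is the ratio of self-similarity of a solution of the continuum sandpile equation near that corner.
\end{remark}

In higher dimensions there is no logarithm.

\begin{thm}\label{thm:high}
For every $d\geq3$ the ratio $\tcl(Q_n)/n^{3d-2}$ converges to a positive finite limit.
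\end{thm}

We do not evaluate this limit.

Both theorems start from a comparison with the random walk killed when it leaves the grid. The comparison works on any graph. Let $V$ be a finite proper subset of the vertices of a connected graph. A site of $V$ topples when its height is at least its degree, and grains leaving $V$ are lost. Let $G(x,z)$ be the Green function of the walk which crosses each edge at rate one and is killed on leaving $V$. Let $T(z)=\sum_xG(x,z)$ be its expected lifetime.

\begin{prop}\label{prop:general}
Suppose that $V$ is connected, has at least two vertices, and that all its vertices have degree at most $m$. With $R=\max_{x,z\in V}T(z)/G(x,z)$ we have
\[
\frac{R}{m+1}-1\leq\tcl(V)\leq(m-1)R .
\]
\end{prop}

\subsection{Relation to Earlier Work}
We follow the strategy which Alevy and Mkrtchyan \cite{AM} used for the limit shape of the leaky sandpile. They invert the equation for the odometer with the Green function of a killed walk. Since the final configuration is bounded, this traps the odometer between two explicit functions, and the problem is reduced to asymptotics of the Green function. Here the sand leaks only at the boundary, so their bounded error becomes a multiple of $T$. The upper bound in Proposition \ref{prop:general} is essentially the bound of \cite{CV}, which is also the starting point of \cite{DFGX}. The matching lower bound holds because a recurrent configuration has no two adjacent empty sites.

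For the constant in Theorem \ref{thm:main} we need the leading term of the error. Here we use the scaling limit theory of Pegden and Smart \cite{PS13} and the theorem of Levine, Pegden and Smart \cite{LPS17} on integer superharmonic functions. Piecewise quadratic solutions indexed by Apollonian packings were constructed in \cite{LPS16} and \cite{PS20}, following Ostojic \cite{Ost}, and the subdivision in Lemma \ref{lem:regular} is a form of their construction. We need in addition a subdivision rule along the diagonal of the quadrant (Lemma \ref{lem:left}). This rule is the source of the cubic equation.

\subsection{Outline}
Section \ref{sec:walk} contains the estimates on the killed walk. In Section \ref{sec:odometer} we express recurrence through an odometer and prove Proposition \ref{prop:general}. The short Section \ref{sec:high} treats the simpler case $d\geq3$. In Section \ref{sec:corner} we construct the self-similar solution, and in Section \ref{sec:plane} we use it to find the planar asymptotics. Section \ref{sec:gamma} evaluates the Green function constant which appears there.

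\section{The Random Walk Killed at the Boundary}\label{sec:walk}

In this section we estimate $G$ and $T$ for $V=Q_n$, $d\geq2$. Write $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$. Then $G$ is symmetric, $G(\cdot,z)$ vanishes outside $V$, and $-\Delta G(\cdot,z)=\delta_z$ in $V$. We use the notation
\begin{gather*}
N=n+1,\qquad \omega=(n,\dots,n),\qquad h(z)=z_1\cdots z_d,\\
K_n=\{z\in Q_n:|z|_\infty\leq N/2\}.
\end{gather*}
The images of $K_n$ under the symmetries of the grid cover $Q_n$. The letters $c$ and $C$ denote positive constants which do not depend on $n$.

The coordinates of the walk are independent, so
\begin{equation}\label{eq:product}
G(x,z)=\int_0^\infty\prod_{i=1}^dq_t(x_i,z_i)\,dt,
\end{equation}
where
\[
q_t(i,j)=\frac2N\sum_{k=1}^ne^{-\lambda_kt}\sin\frac{k\pi i}N\sin\frac{k\pi j}N,\qquad \lambda_k=4\sin^2\frac{k\pi}{2N},
\]
is the transition kernel of the killed walk on $\{1,\dots,n\}$. We first show that the far corner is the worst place for a source.

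\begin{lem}\label{lem:far}
For $x\in Q_n$ and $z\in K_n$ we have
\[G(x,z)\geq G(\omega,z)\geq c\,h(z)N^{2-3d}.\]
\end{lem}

\begin{proof}
Fix $1\leq i<n$ and $j\leq N/2$, and put $m=(i+n)/2\geq j$. The function $F_t(k)=q_t(2m-k,j)-q_t(k,j)$ is odd about $m$ and solves the heat equation for $m<k\leq n$. It is nonnegative there at $t=0$, and $F_t(N)=q_t(i-1,j)\geq0$. The maximum principle gives $F_t(n)\geq0$, that is, $q_t(i,j)\geq q_t(n,j)$. With \eqref{eq:product} this proves the first inequality.

For the second, use $|\sin k\theta|\leq k|\sin\theta|$, $\lambda_k\geq4k^2/N^2$ and $\lambda_1\leq\pi^2/N^2$. When $t\geq N^2$, the terms with $k\geq2$ in $q_t(n,j)$ are together at most $\sum_{k\geq2}k^2e^{\pi^2-4k^2}<\frac12$ times the first term in absolute value. Hence $q_t(n,j)\geq cjN^{-3}$ for $N^2\leq t\leq2N^2$, and we integrate over these $t$.
\end{proof}

\begin{lem}\label{lem:asym}
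There is a continuous function $H>0$ on $[0,\frac12]^d$ such that
\[
N^{3d-2}\frac{G(\omega,z)}{h(z)}=H(z/N)+o(1)
\]
uniformly in $z\in K_n$. For $d=2$ the number $\gamma=H(0)$ is
\begin{equation}\label{eq:gamma}
\gamma=2\pi^3\sum_{k\geq1}\frac{(-1)^{k+1}k^3}{\sinh k\pi}.
\end{equation}
\end{lem}

\begin{proof}
Expanding in sines in the first $d-1$ coordinates gives
\[
G(\omega,z)=\sum_{k\in\{1,\dots,n\}^{d-1}}\frac{\sinh\alpha_kz_d}{\sinh\alpha_kN}\prod_{i<d}\left(\frac{2(-1)^{k_i+1}}N\sin\frac{k_i\pi}N\sin\frac{k_i\pi z_i}N\right),
\]
where $\alpha_k>0$ and $2\cosh\alpha_k-2=\sum_i\lambda_{k_i}$. We have $c|k|\leq N\alpha_k\leq\pi|k|$, and $N\alpha_k\to\pi|k|$ for fixed $k$. After multiplication by $N^{3d-2}/h(z)$, the $k$-th term is at most $C|k|^{2d-1}e^{-c|k|}$ in absolute value, since $z_d\leq N/2$. For fixed $k$ it equals, up to a uniform $o(1)$,
\[
\frac{\sinh\pi|k|\xi_d}{\xi_d\sinh\pi|k|}\prod_{i<d}2\pi(-1)^{k_i+1}k_i\frac{\sin k_i\pi\xi_i}{\xi_i},\qquad \xi=z/N.
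\]
Let $H(\xi)$ be the sum of these expressions. It is positive by Lemma \ref{lem:far}.
\end{proof}

\begin{lem}\label{lem:T}
For $z\in Q_n$ we have $T(z)\leq\frac12\min_iz_i(N-z_i)$. If $d\geq3$, then $T(z)/h(z)$ is bounded and tends to $0$ as $|z|_\infty\to\infty$, uniformly in $n$.
\end{lem}

\begin{proof}
Both $T$ and $z_i(N-z_i)/2$ have Laplacian $-1$, so the first claim follows from the maximum principle. A walk on $\Z$ started at $j\geq1$ avoids $0$ until time $t$ with probability at most $\min(1,Cj/\sqrt t)$. Therefore
\[
\frac{T(z)}{h(z)}\leq\int_0^\infty\min\left(\frac1{|z|_\infty},\frac C{\sqrt t}\right)\min\left(1,\frac C{\sqrt t}\right)^{d-1}dt,
\]
and for $d\geq3$ dominated convergence applies.
\end{proof}

\section{Recurrence and the Odometer}\label{sec:odometer}

In this section $V$ is as in Proposition \ref{prop:general}. A nonempty set $F\subset V$ is \emph{forbidden} for a configuration $s$ if each $x\in F$ has more than $s(x)$ neighbors in $F$. We use three standard facts \cite{Dhar,HLMPPW,FLP}.
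\begin{enumerate}
\item A stable configuration is recurrent if and only if it has no forbidden set.
\item For each $f\colon V\to\Z$ there is a unique integer-valued function $u_f$, vanishing outside $V$, such that $f+\Delta u_f$ is recurrent on $V$.
\item (Least action.) For $f\geq0$, the \emph{odometer}, which counts the topplings at each site during stabilization, is the least integer-valued $u\geq0$ vanishing outside $V$ with $f+\Delta u\leq\deg-1$ on $V$.
\end{enumerate}
The following comparison principle is also well known.

\begin{lem}\label{lem:compare}
Let $B$ be a finite set of vertices and let $f,u,u'$ be integer-valued. Suppose that $f+\Delta u$ has no forbidden set in $B$, that $f+\Delta u'\leq\deg-1$ on $B$, and that $u\leq u'$ on the outer boundary of $B$. Then $u\leq u'$ on $B$.
\end{lem}

\begin{proof}
Otherwise let $F\subset B$ be the set where $u-u'$ takes its positive maximum. If $x\in F$ has $j$ neighbors in $F$, then $\Delta(u-u')(x)\leq j-\deg(x)$. So $(f+\Delta u)(x)\leq j-1$, and $F$ is forbidden.
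\end{proof}

\begin{lem}\label{lem:criterion}
The stabilization of $f\geq0$ is recurrent if and only if $u_f\geq0$.
\end{lem}

\begin{proof}
Let $u$ be the odometer. If the stabilization is recurrent, then $u_f=u\geq0$ by uniqueness. Conversely, if $u_f\geq0$, then $u\leq u_f$ by least action, while $u_f\leq u$ by Lemma \ref{lem:compare}.
\end{proof}

We now trap $u_f$ between two functions given by the killed walk. Write $Gf(z)=\sum_xf(x)G(x,z)$.

\begin{lem}\label{lem:sandwich}
If all degrees in $V$ are at most $m$, then
\[
Gf-(m-1)T\leq u_f\leq Gf-\frac{T}{m+1}.
\]
\end{lem}

\begin{proof}
With $s=f+\Delta u_f$ we have $u_f=Gf-Gs$. The lower bound follows from $s\leq m-1$. Two adjacent empty sites form a forbidden set, so every site of $V$ is occupied or adjacent to an occupied site. Since $G(\cdot,z)$ is superharmonic in $V$,
\[
T(z)\leq\sum_{x:s(x)\geq1}\Bigl(G(x,z)+\sum_{y\sim x}G(y,z)\Bigr)\leq(m+1)Gs(z).\qedhere
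\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:general}]
If $|f|\geq(m-1)R$, then $Gf\geq(m-1)T$, so $u_f\geq0$ and the stabilization is recurrent. On the other hand, for every $x$ the configuration $f=(\tcl(V)+1)\delta_x$ has $u_f\geq0$. Hence $(\tcl(V)+1)G(x,z)\geq T(z)/(m+1)$ for all $z$.
\end{proof}

\section{The Transience Class in Dimension Three and Higher}\label{sec:high}

When $d\geq3$, the error in Lemma \ref{lem:sandwich} matters only at bounded distance from a corner. This lets us compare grids of different sizes directly.

\begin{proof}[Proof of Theorem \ref{thm:high}]
Let $a_n$ be the least integer $a$ such that $u_{a\delta_\omega}\geq0$. Then $a_n\leq\tcl(Q_n)+1$. Put $\ell=\liminf a_nN^{2-3d}$. Lemmas \ref{lem:far} and \ref{lem:T} and Proposition \ref{prop:general} show that $\ell<\infty$. At $z=(1,\dots,1)$, Lemma \ref{lem:sandwich} gives $a_nG(\omega,z)\geq T(z)/(2d+1)\geq c$, so $\ell>0$ by Lemma \ref{lem:asym}.

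Fix $\varepsilon>0$. By symmetry it is enough to show that for all large $n$, every $f\geq0$ with $|f|\geq(\ell+3\varepsilon)N^{3d-2}$ has $u_f\geq0$ on $K_n$. For $z\in K_n$ we have
\[u_f(z)\geq|f|\,G(\omega,z)-(2d-1)T(z).\]
By the lemmas of Section \ref{sec:walk} we can fix $M$ such that, for all large $n$,
\begin{align*}
u_f(z)&\geq0&&\text{if } z\in K_n\text{ and }|z|_\infty\geq M,\\
u_f(z)&\geq(\ell+2\varepsilon)H(0)h(z)&&\text{if } z\in K_n\text{ and }|z|_\infty=M.
\end{align*}
Now choose a large $n'$ with $a_{n'}\leq(\ell+\varepsilon)(n'+1)^{3d-2}$, and let $u'\geq0$ be the function $u_{a_{n'}\delta_\omega}$ of the grid $Q_{n'}$. By Lemmas \ref{lem:sandwich} and \ref{lem:asym}, $u'(z)\leq(\ell+2\varepsilon)H(0)h(z)$ when $|z|_\infty=M$. On $Q_{M-1}$ the configuration $\Delta u'$ has no forbidden set and $\Delta u_f\leq2d-1$. Both functions vanish on the coordinate hyperplanes. Lemma \ref{lem:compare} gives $u_f\geq u'\geq0$ on $Q_{M-1}$.
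\end{proof}

\section{A Self-Similar Solution in the Quadrant}\label{sec:corner}

From now on $d=2$, and we identify $z=(x,y)$ with $x+iy$. In this section $c$ denotes the center of a disk.

\subsection{The Band Packing}
To a disk $D$ with center $c=a+ib$ and radius $r$ we associate the matrix
\[
A_D=\frac12\begin{pmatrix}r+a&b\\b&r-a\end{pmatrix},\qquad\text{so that}\qquad 2A_Dz=rz+c\bar z.
\]
In the strip $0\leq\Re c\leq2$ place the unit disks $D_\beta$ with centers $1+2i\beta$, $\beta\in\Z$. The rest of the strip consists of curvilinear triangles, which we call \emph{gaps}. Inserting the inscribed disk into a gap divides it into three new gaps. The \emph{band packing} $\cB$ consists of the disks $D_\beta$, all disks obtained by repeated insertions, and their translates by $2\Z$. It is invariant under $c\mapsto c+2i$ and $c\mapsto-\bar c$. On matrices, the first map adds the Hessian of $xy$ and the second exchanges $x$ and $y$.

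A gap with a side on the imaginary axis is a \emph{left gap}, and every other gap is \emph{regular}. The disks in the strip touching the imaginary axis are Ford disks. For a reduced fraction $\beta$ with denominator $p$ there is one with center $p^{-2}+2i\beta$, radius $p^{-2}$ and matrix
\begin{equation}\label{eq:ford}
\begin{pmatrix}p^{-2}&\beta\\\beta&0\end{pmatrix}.
\end{equation}
A left gap lies between Ford disks with fractions $\beta_1<\beta_2$ and denominators $p,q$, where $\beta_2-\beta_1=1/(pq)$. Its inscribed disk belongs to the mediant, which has denominator $p+q$.

Let $\kappa\approx0.5832$ be the positive solution of
\begin{equation}\label{eq:kappa}
\kappa(\kappa+1)(2\kappa+1)=2.
\end{equation}
The number $\delta=\kappa(\kappa+1)$ satisfies $\delta^2(4\delta+1)=4$, and therefore $1+\delta$ is the number $\Lambda$ of Theorem \ref{thm:main}. The goal of this section is the following.

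\begin{prop}\label{prop:profile}
There is a continuous function $v$ on $[0,\infty)^2$, whose gradient is locally Lipschitz on $[0,\infty)^2\setminus\{0\}$, such that
\begin{enumerate}
\item $v=0$ on both axes,
\item $v(\Lambda z)=\Lambda^2(v(z)+xy)$,
\item for almost every $z$ we have $\nabla^2v(z)=I+A_D$ for some $D\in\cB$.
\end{enumerate}
\end{prop}

We will construct the graph of the gradient of $v-|z|^2/2$ over the wedge $W=\{0\leq x\leq y\}$.

\subsection{Labelling the Points of Tangency}
Encode a point $z$ and a gradient $w$ by the vector $e=(\bar z,2w)\in\C^2$. We call $z$ the \emph{shadow} of $e$, and for $e\neq0$ we call $[e]=2w/\bar z\in\C\cup\{\infty\}$ its \emph{slope}. To a disk $D$, and to the half-plane $\HH=\{\Re c\geq2\}$, we attach the real planes
\begin{align*}
L_D&=\{(\bar z,2A_Dz):z\in\C\},\\
L_\HH&=\{(\bar z,2w):\Re z=0,\ \Im w=-\Im z\}.
\end{align*}
Counting $\HH$ as a disk, these have the following properties.
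\begin{enumerate}
\item[(P1)] The slopes of the nonzero vectors of $L_D$ make up $\partial D$. For a bounded disk, $[e]=c+re^{2i\arg z}$.
\item[(P2)] The form $\Re\det(e,e')=2(z\cdot w'-z'\cdot w)$ vanishes on $L_D$. In general it vanishes on the graph of a real matrix exactly when the matrix is symmetric.
\item[(P3)] If $e\in L_D$ and $D'$ is externally tangent to $D$ at $[e]$, then $ie\in L_{D'}$.
\end{enumerate}
The first two are immediate. For (P3), note that $ie$ has the same slope as $e$, while its shadow is turned by a right angle, so $e^{2i\arg z}$ changes sign. If one of the disks is $\HH$, use that a nonzero vector with imaginary shadow lies in $L_\HH$ when its finite slope has real part $2$. The same computation shows that, for a bounded disk, $iL_D$ is the graph of $A_D-rI$.

A \emph{stage} is a family of disks obtained from the $D_\beta$ by finitely many insertions. A \emph{labelling} of a stage assigns a vector in $\C^2$ to each point where a disk touches another disk or a side of the strip, subject to three conditions.
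\begin{enumerate}
\item[(L1)] The labels on a disk $D$ lie in a translate of $L_D$. The labels on the right side of the strip lie in $L_\HH$. The labels on the left side have both $z$ and $w$ in $\R(1,1)$.
\item[(L2)] For a regular gap with inscribed disk $D$, the differences of its three labels span $iL_D$ over $\R$.
\item[(L3)] For a left gap with denominators $p,q$, let $S_1,S_2$ be the labels of its lower and upper corners on the axis, and let $X$ be the third label. For some $\rho>0$, the shadows of $X-S_1$ and $X-S_2$ are
\[
\rho\bigl(p,\ q+(1+\kappa)p\bigr)\quad\text{and}\quad\rho\bigl(-\kappa q,\ \kappa p+(1-\kappa)q\bigr).
\]
\end{enumerate}
The \emph{edge} of a side of a gap is the difference of the labels at its ends. Under (L1) and (L2), the slope of each edge of a regular gap is the point where that side touches the inscribed disk. Conversely, by (P3), condition (L2) holds once two edges are nonzero and have these slopes.

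In (L3), the shadow of $S_2-S_1$ is $\rho(p+\kappa q)(1,1)$. Its $w$-component is also diagonal, since by \eqref{eq:ford} the difference of its two coordinates is
\begin{equation}\label{eq:diag}
\rho\left(\frac1p+\frac\kappa q-(\beta_2-\beta_1)(q+\kappa p)\right)=0.
\end{equation}

\begin{lem}\label{lem:initial}
The initial stage has a labelling.
\end{lem}

\begin{proof}
Give the points where $D_\beta$ touches the left side, the disk $D_{\beta+1}$ and the right side the respective shadows
\[
s_\beta=\Lambda^\beta\kappa(1,1),\qquad x_\beta=\Lambda^\beta\delta(1,1+\kappa),\qquad y_\beta=\Lambda^\beta(0,1).
\]
On $D_\beta$ put $w=A_{D_\beta}z-\Lambda^\beta(1+\kappa,1)$. The formulas for $\beta$ and $\beta+1$ agree at $x_\beta$. The vector $w$ is diagonal at $s_\beta$ and has second coordinate $-\Lambda^\beta$ at $y_\beta$. This is (L1).

By \eqref{eq:kappa}, $x_\beta-y_\beta=\Lambda^\beta\delta(1,\frac12)$ and $x_\beta-y_{\beta+1}=\Lambda^\beta\delta(1,-\frac12)$. For these directions $e^{2i\arg z}=(3\pm4i)/5$. These unit vectors point from the centers of $D_\beta$ and $D_{\beta+1}$ to the center $\frac74+(2\beta+1)i$ of the inscribed disk, which gives (L2). Finally,
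\[x_\beta-s_\beta=\Lambda^\beta\kappa^2(1,2+\kappa),\qquad x_\beta-s_{\beta+1}=\Lambda^\beta\kappa^2(-\kappa,1),\]
which is (L3) with $p=q=1$.
\end{proof}

\begin{lem}\label{lem:regular}
A labelling can be extended when a disk is inserted in a regular gap.
\end{lem}

\begin{proof}
Call the surrounding disks $D^1,D^2,D^3$ and the inserted disk $D^4$. Let $P_j$ be the label of the corner opposite $D^j$, and put
\[e_1=P_3-P_2,\qquad e_2=P_1-P_3,\qquad e_3=P_2-P_1.\]
Use the M\"obius coordinate in which $[\alpha_1e_1+\alpha_2e_2]$ becomes $\alpha_1/\alpha_2$. Then $\partial D^4$ is the real line, and it touches $D^1,D^2,D^3$ at $\infty,0,1$. Since these three disks are mutually tangent, $\partial D^1$ is the line $\Im=t$ with $t=\pm1$, and $D^2,D^3$ have diameter $1$.

The number $\det(e_1,e_2)$ is nonzero and imaginary. By (P2), a vector $\alpha_1e_1+\alpha_2e_2$ of $L_{D^1}$ has $\alpha_2$ real, and then (P1) shows that $e_2+ite_1\in L_{D^1}$. A cyclic permutation of the indices changes the coordinate by an element of $SL_2(\R)$, so it preserves $t$. Thus $e_{j+1}+ite_j\in L_{D^j}$ for all $j$ modulo $3$. We give the point $D^j\cap D^4$ the label
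\[
P_j'=\tfrac13(P_1+P_2+P_3+ite_j).
\]
The differences of the $P_j'$ lie in $L_{D^4}$ by (L2). Moreover
\begin{equation}\label{eq:child}
\begin{aligned}
P_1'-P_3&=\tfrac13(e_2-e_1+ite_1)\in L_{D^1},\\
P_2'-P_3&=\tfrac13(e_2-e_1+ite_2)\in L_{D^2}.
\end{aligned}
\end{equation}
By cyclic symmetry (L1) holds. The two edges in \eqref{eq:child} have coordinates $-1+it$ and $(-1+it)/2$. The disk inscribed between $D^1,D^2,D^4$ has diameter $1$ and touches the real line at $-1$, so it touches $D^1$ and $D^2$ at exactly these points. This proves (L2) for one new gap, and the other two are symmetric.
\end{proof}

\begin{lem}\label{lem:left}
A labelling can be extended when a disk is inserted in a left gap.
\end{lem}

\begin{proof}
Use the notation of (L3) and put $m=p+q$. Let $D^1,D^2,D^3$ be the lower, upper and inserted disks, with matrices $A_1,A_2,A_3$. Set
\[
\sigma=\frac2{2\kappa+3}\approx0.480,\qquad \tau=1-\kappa-\frac\sigma2\approx0.177.
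\]
Equation \eqref{eq:kappa} is equivalent to $\kappa\tau=\kappa-\sigma$.

Let $z_1=(p,q+p/2)$ and $z_2=(-q,p+q/2)$, and let $e_j\in L_{D^j}$ have shadow $z_j$. From \eqref{eq:ford} we compute
\begin{gather}
(A_1-A_3)z_1=(A_2-A_3)z_2=\left(\frac{q-p}{2m^2},-\frac1m\right),\label{eq:close}\\
z_1\cdot(A_2-A_1)z_2=0.\label{eq:iso}
\end{gather}
Label $D^1\cap D^3$ by $X'=X-\rho\sigma e_1$ and $D^2\cap D^3$ by $X''=X-\rho\sigma e_2$. By \eqref{eq:close}, $X''-X'\in L_{D^3}$. Label the new point on the axis by the vector $S'\in X'+L_{D^3}$ determined by the second line of the following list of shadows:
\begin{align*}
X'-S_1:&\quad(1-\sigma)\rho\,\bigl(p,\ m+(1+\kappa)p\bigr),\\
X'-S':&\quad(1-\sigma)\rho\,\bigl(-\kappa m,\ \kappa p+(1-\kappa)m\bigr),\\
X''-S':&\quad\tau\rho\,\bigl(m,\ q+(1+\kappa)m\bigr),\\
X''-S_2:&\quad\tau\rho\,\bigl(-\kappa q,\ \kappa m+(1-\kappa)q\bigr).
\end{align*}
The other three lines follow by comparing coefficients of $p$ and $q$, using $\kappa\sigma=1-3\sigma/2$ and $\kappa\tau=\kappa-\sigma$. So both new left gaps satisfy (L3), and \eqref{eq:diag} completes the proof of (L1).

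It remains to check (L2) for the gap between $D^1,D^2,D^3$. The vectors $z_1,z_2$ are independent. By \eqref{eq:iso} and (P2), the real span of $e_1,e_2$ is the graph of a symmetric matrix, say $z\mapsto(r_0z+c_0\bar z)/2$ with $r_0\in\R$. This graph contains a nonzero vector of each $L_{D^j}$. Hence the centers and radii of the three disks satisfy $|c_j-c_0|=|r_j-r_0|$. The disks have no common point, so $r_0\neq0$. Thus the circle with center $c_0$ and radius $|r_0|$ touches all three, externally if $r_0<0$ and internally otherwise. It is one of their two Soddy circles. One of these is the imaginary axis, so it is the inscribed circle, and $r_0<0$. This is (L2).
\end{proof}

We always use the labels given by these three lemmas. They do not depend on the order of the insertions.

\subsection{The Shadows Tile the Wedge}
We need a polygonal version of a familiar property of curves, such as the deltoid, whose tangent line makes a single half-turn.

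\begin{lem}\label{lem:winding}
Suppose that the consecutive edges of a closed polygon lie on lines making angles $\theta_1\geq\theta_2\geq\dots\geq\theta_k\geq\theta_1-\pi$ with the real axis. Then the winding number of the polygon is nonnegative almost everywhere.
\end{lem}

\begin{proof}
Fix $z$ on none of these lines and let $\nu$ be the winding number about $z$. Move a point $P$ once around the polygon together with an angle $\theta$. The angle equals $\theta_j$ on the $j$-th edge and decreases continuously while $P$ waits at a vertex, ending at $\theta_1-\pi$. The total change of $\arg(P-z)-\theta$ is $2\pi\nu+\pi$. This quantity can meet $\pi\Z$ only while $P$ is waiting, and then it is increasing. So its total change exceeds $-\pi$, and $\nu\geq0$.
\end{proof}

The \emph{faces} of a stage are its disks and gaps. For a face $F$, list its labels in clockwise order and join their shadows. Let $\chi_F$ be the winding number of the resulting polygon.

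\begin{lem}\label{lem:tiling}
At every stage, $\chi_F\geq0$ and $\sum_F\chi_F=1_W$ almost everywhere.
\end{lem}

\begin{proof}
For a left gap the clockwise order is $S_1,S_2,X$, and by (L3) the shadows form a counterclockwise triangle. The edges of a regular gap lie in $iL_D$, so their slopes are $c-re^{2i\arg z}$. These run clockwise around the inscribed disk $D$, and Lemma \ref{lem:winding} applies.

For a disk, by (P1) and Lemma \ref{lem:winding}, it suffices to show that the slope of each edge lies on the arc to which the edge belongs. We know this for sides of regular gaps. For a left gap, the difference of the two centers is $(p+iq)^2/(pq)^2$. So its side on the lower disk corresponds to directions between $\arg(p+iq)$ and $\pi/2$, and its side on the upper disk to directions between $\pi/2$ and $\arg(-q+ip)$. The directions in (L3) lie in these ranges because $0<\kappa<1$.

Each arc belongs to two faces and is traversed by them in opposite directions. In the sum of all the polygons only the edges from the two sides of the strip remain, and they trace $\partial W$. At the initial stage the polygons lie in $W$ and are locally finite away from $0$, so $\sum_F\chi_F=1_W$. An insertion changes finitely many polygons and leaves their sum, as a $1$-chain, unchanged.
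\end{proof}

\subsection{Passing to the Limit}

\begin{proof}[Proof of Proposition \ref{prop:profile}]
By Lemma \ref{lem:tiling}, the \emph{tiles} $\{\chi_F=1\}$ partition $W$ up to a null set. Let $\phi_F$ be the affine map $z\mapsto w$ which interpolates the labels of $F$, with linear part $A_F$ if $F$ is a disk. Put $\Phi=\sum_F\chi_F\phi_F$. If two faces share an arc, their affine maps agree on the corresponding segment. So the jump terms in the distributional derivative of $\Phi$ cancel inside $W$, and $\Phi$ is continuous and piecewise affine on $W\setminus\{0\}$. Along $\partial W$ it interpolates the labels. By (L1),
\begin{equation}\label{eq:bc}
\Phi(x,x)\in\R(1,1),\qquad \Im\Phi(0,y)=-y.
\end{equation}

We claim that $\Phi$ is locally Lipschitz, uniformly over all stages. Its derivative is $A_D$ on the tile of a disk $D$, and $A_D-rI$ on the tile of a regular gap with inscribed disk $D$. On the tile of a left gap it agrees with the two Ford matrices on the two vectors in (L3). These vectors have length at most $C\rho(p+q)$ and cross product $\rho^2(p+\kappa q)(q+\kappa p)$, so the sine of their angle is bounded below. Hence the derivative is at most $C(1+|\beta|)$ for all faces from $D_\beta$ to $D_{\beta+1}$.

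The tiles of these faces depend only on the insertions between $D_{\beta-1}$ and $D_{\beta+2}$. If only those insertions are made, the initial tiles of all faces below $D_{\beta-1}$ and above $D_{\beta+2}$ are unchanged. They cover $W$ outside an annulus $\Lambda^\beta/C\leq|z|\leq C\Lambda^\beta$. So the tiles in question lie in this annulus, and the claim follows.

We may therefore fill all gaps at once. Let $\Phi_j$ be the map obtained after $j$ such rounds. The map $(z,w)\mapsto\Lambda(z,w+i\bar z)$ acts complex-linearly on $\C^2$, shifts slopes by $2i$, and shifts the initial labelling by one period. It commutes with both insertion rules, so
\begin{equation}\label{eq:scale}
\Phi_j(\Lambda z)=\Lambda\bigl(\Phi_j(z)+(y,x)\bigr).
\end{equation}

Next we show that the gaps become negligible. Let $E$ be the sum of the squared side lengths of the shadow triangle of a gap, and let $\mathsf a$ be its area. An insertion changes $\Phi$ only in the convex hull of the six shadows involved, which has area at most $CE$.

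For a regular gap, number the corners so that their shadows run counterclockwise. Let $\zeta_1,\zeta_2$ be the shadows of $P_1-P_3$ and $P_2-P_3$. By \eqref{eq:child}, the new triangle $P_3,P_2',P_1'$ has sides
\[\tfrac13(\zeta_1+\zeta_2-it\zeta_1)\quad\text{and}\quad\tfrac13(\zeta_1+\zeta_2+it\zeta_2),\]
and signed area $(t|\zeta_1+\zeta_2|^2-2\mathsf a)/18$. This is nonnegative by Lemma \ref{lem:tiling}, so $t=1$. The squared sides of the new triangle then add up to
\[\tfrac19\left(3|\zeta_1+\zeta_2|^2+|\zeta_1|^2+|\zeta_2|^2-8\mathsf a\right).\]
The sum of $|\zeta_1+\zeta_2|^2$ over the three corners is $3E$. Thus the totals for the three new gaps are
\[
E'=\frac{11E-24\mathsf a}9,\qquad \mathsf a'=\frac{E-2\mathsf a}6.
\]
The eigenvalues of this linear map are $(4\pm\sqrt{13})/9$, and both lie in $(0,1)$.

For a left gap, $E$ is comparable to $\ell^2$, where $\ell=\rho(p+\kappa q)$. The two new left gaps have $\ell'+\ell''=\ell$, $\ell'\geq(1-\sigma)\ell$ and $\ell''\geq\tau\ell$. So $\ell'^2+\ell''^2\leq(1-\tau)\ell^2$, and the new regular gap has $E\leq C\ell^2$. It follows that the sum of $E$ over the gaps in one period decays exponentially in the number $j$ of rounds.

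By the Borel--Cantelli lemma, for almost every $z$ the sequence $\Phi_j(z)$ is eventually constant and $z$ eventually lies in the tile of a disk. The uniform Lipschitz bounds show that $\Phi_j$ converges locally uniformly on $W\setminus\{0\}$ to a locally Lipschitz map $\Phi_\infty$. Two Lipschitz maps have the same derivative almost everywhere on the set where they agree. Hence the derivative of $\Phi_\infty$ is almost everywhere of the form $A_D$ with $D\in\cB$.

In particular this derivative is symmetric, so $\Phi_\infty=\nabla\tilde v$ for some function $\tilde v$. By \eqref{eq:scale}, $\Phi_\infty$ is bounded near $0$, and we normalize $\tilde v(0)=0$. Extend $\tilde v$ to the quadrant by $\tilde v(x,y)=\tilde v(y,x)$. By \eqref{eq:bc} its gradient is continuous across the diagonal, and $v=\tilde v+|z|^2/2$ vanishes on the axes. Property (2) follows from \eqref{eq:scale}, and (3) extends to the whole quadrant by the reflection symmetry of $\cB$.
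\end{proof}

\section{The Transience Class of the Square Grid}\label{sec:plane}

Let $U_M$ be the function $u_f$ for $f=0$ on the grid $Q_{M-1}$. Thus $U_M$ is integer-valued, it vanishes outside $Q_{M-1}$, and $\Delta U_M$ is the identity of the sandpile group on $Q_{M-1}$. Lemmas \ref{lem:sandwich} and \ref{lem:T} give
\begin{equation}\label{eq:Ubound}
-\tfrac32\min\bigl(x(M-x),y(M-y)\bigr)\leq U_M(z)\leq0
\end{equation}
on $Q_{M-1}$. In particular $\Delta U_M\leq3$ on all of $\Z^2$. We first find the behavior of $U_M$ near the corner. We then compare $u_f$ to $U_M$ plus an integer multiple of the harmonic function $xy$.

\subsection{Comparison with the Self-Similar Solution}
We use two published results. The first is due to Levine, Pegden and Smart.

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{LPS17}}]\label{thm:LPS}
For each $D\in\cB$ there is $g_D\colon\Z^2\to\Z$ with $\Delta g_D\leq1$ and $g_D(z)=\frac12z\cdot A_Dz+o(|z|^2)$. It is maximal: if $g\colon\Z^2\to\Z$ satisfies $\Delta g\leq1$ and $g\geq g_D$, then $g-g_D$ is bounded.
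\end{thm}

The second is due to Pegden and Smart.

\begin{lem}[{\cite[Lemma 4.1]{PS13}}]\label{lem:PS}
Let $g_M\colon\Z^2\to\Z$ satisfy $\Delta g_M\leq3$. Suppose that along a sequence $M\to\infty$ the functions $M^{-2}g_M(M\,\cdot)$ converge uniformly near $z_0$ to a continuous function, which is twice differentiable at $z_0$ with Hessian $A$. Then for each $\varepsilon>0$ there is $g\colon\Z^2\to\Z$ with $\Delta g\leq3$ and $g(z)\geq\frac12z\cdot(A-\varepsilon I)z$ for all $z$.
\end{lem}

We also use standard facts about the Laplacian, collected in \cite[Sections 2 and 3]{PS13}. Since $0\leq\Delta U_M\leq3$ on $Q_{M-1}$ and \eqref{eq:Ubound} holds, every sequence $M\to\infty$ has a subsequence along which $M^{-2}U_M(M\,\cdot)$ converges uniformly on $[0,1]^2$. The limit $U$ is continuous, vanishes on the boundary and has bounded Laplacian inside. A function with locally bounded Laplacian is twice differentiable almost everywhere. If such a function is continuous on $[0,1]^2$ and its maximum exceeds its maximum on the boundary, then its Hessian is negative definite on a set of positive measure.

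Let $v$ be as in Proposition \ref{prop:profile}. It vanishes on the axes and is locally Lipschitz away from $0$. So there is an integer $C_0$ with $|v|\leq C_0xy$ on the boundary of $[0,1]^2$. The next proof follows the uniqueness argument of \cite{PS13}.

\begin{lem}\label{lem:limit}
Every subsequential limit $U$ satisfies $|U-v|\leq C_0xy$ on $[0,1]^2$.
\end{lem}

\begin{proof}
The Hessians of $v\pm C_0xy$ are almost everywhere of the form $I+A_D$ with $D\in\cB$. Let $g_0(z)=\frac12x(x+1)+\frac12y(y+1)$, which is integer-valued and has Laplacian $2$.

Suppose that $U>v+C_0xy$ somewhere. Then there are an interior point $z_0$ of twice differentiability and a disk $D\in\cB$ with $\nabla^2U(z_0)<I+A_D$. Let $g=g_0+g_D$, and let $z_M,p_M\in\Z^2$ be nearest to $Mz_0$ and $M\nabla U(z_0)$. The function
\[
g_M(z)=g(z-z_M)-g(0)+p_M\cdot(z-z_M)+U_M(z_M)-1
\]
has Laplacian at most $3$. Its rescalings converge to the quadratic with Hessian $I+A_D$ which is tangent to $U$ at $z_0$. So for small $r$ and large $M$ in the subsequence, $g_M\geq U_M$ on the outer boundary of the lattice disk of radius $rM$ about $z_M$. Lemma \ref{lem:compare} gives $g_M(z_M)\geq U_M(z_M)$, which is false.

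Suppose that $U<v-C_0xy$ somewhere. Then $\nabla^2U(z_0)>I+A_D$ for some $z_0$ and $D\in\cB$. Lemma \ref{lem:PS} gives an integer-valued $g$ with $\Delta g\leq3$ and $g(z)\geq\frac12z\cdot(I+A_D)z+\varepsilon|z|^2$ for some $\varepsilon>0$. Then $\Delta(g-g_0)\leq1$ and $g-g_0-g_D\to+\infty$ as $|z|\to\infty$. After adding a constant to $g$, this contradicts the maximality of $g_D$.
\end{proof}

\subsection{Iterating over Scales}

\begin{lem}\label{lem:step}
There is an integer $C_1$ with the following property. For every integer $k\geq2$, all $M\geq M_*(k)$ and $M'=\lfloor M\Lambda^{-k}\rfloor$, we have
\[|U_M+kxy-U_{M'}|\leq C_1xy\quad\text{on }Q_{M'-1}.\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:profile}(2), the function $v+kxy$ takes the value $\Lambda^{-2k}v(z)$ at the point $\Lambda^{-k}z$. By Lemma \ref{lem:limit} and compactness, the function $F=U_M+kxy$ therefore satisfies $|F|\leq C_2M'^2$ on $[0,2M']^2$ for all large $M$. Here $C_2$ does not depend on $k$. Also $F$ vanishes on the axes, and $|\Delta F|\leq3$ inside this square. The maximum principle gives
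\[
|F(x,y)|\leq\tfrac32x(2M'-x)+C_2\bigl((y-M')^2+x(4M'-x)\bigr),
\]
because the right side has Laplacian $-3$ and dominates $|F|$ on the boundary of the square. On the line $y=M'$ this gives $|F|\leq(3+4C_2)xy$, and the same holds on $x=M'$ by symmetry. Let $C_1=\lceil3+4C_2\rceil$. Then
\[U_M+(k-C_1)xy\leq U_{M'}\leq U_M+(k+C_1)xy\]
on the outer boundary of $Q_{M'-1}$. All three functions are integer-valued. On $Q_{M'-1}$ their Laplacians are at most $3$ and have no forbidden set. Lemma \ref{lem:compare} extends both inequalities to $Q_{M'-1}$.
\end{proof}

\begin{prop}\label{prop:U}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that for all $M$ and $z\in Q_{M-1}$,
\[
\left|\frac{U_M(z)}{xy}+\log_\Lambda\frac M{|z|_\infty}\right|\leq\varepsilon\log_\Lambda M+C_\varepsilon.
\]
\end{prop}

\begin{proof}
Take $k\geq\max(2,C_1/\varepsilon)$. Put $M_0=M$ and $M_{j+1}=\lfloor M_j\Lambda^{-k}\rfloor$. Let $J$ be the first index with $M_J<M_*(k)$ or $M_{J+1}\leq|z|_\infty$. Then $1<M_J/|z|_\infty\leq C(k)$ and $0\leq M\Lambda^{-Jk}-M_J\leq2$. Hence $Jk=\log_\Lambda(M/|z|_\infty)+O_k(1)$. Applying Lemma \ref{lem:step} $J$ times gives
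\[|U_M(z)+Jkxy-U_{M_J}(z)|\leq JC_1xy\leq\varepsilon Jkxy.\]
Finally, $|U_{M_J}(z)|\leq\frac32M_J\min(x,y)\leq\frac32C(k)xy$ by \eqref{eq:Ubound}.
\end{proof}

\subsection{Proof of the Planar Asymptotics}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\gamma$ be as in \eqref{eq:gamma} and fix $0<\varepsilon<\frac14$. By Lemma \ref{lem:asym} there is $\eta\in(0,\frac12)$ such that, for large $n$ and $M=\lfloor\eta N\rfloor$,
\begin{equation}\label{eq:Gcorner}
(1-\varepsilon)\gamma xy\leq N^4G(\omega,z)\leq(1+\varepsilon)\gamma xy\quad\text{for }z\in Q_M.
\end{equation}
Below, $C$ may depend on $\varepsilon$ and $\eta$. Given $f\geq0$, write $|f|=bN^4/\gamma$.

For the upper bound, let $z\in K_n$ with $|z|_\infty\geq M$. Then $T(z)\leq Cxy$ by Lemma \ref{lem:T}. Lemmas \ref{lem:sandwich} and \ref{lem:far} give
\[
u_f(z)\geq|f|\,G(\omega,z)-Cxy\geq(cb-C)xy,
\]
which is nonnegative once $b$ is large. When $|z|_\infty=M$, \eqref{eq:Gcorner} improves this to $u_f(z)\geq b_-xy$, where $b_-=\lfloor(1-\varepsilon)b-C\rfloor$. Since $\Delta u_f\leq3$, Lemma \ref{lem:compare} and Proposition \ref{prop:U} give
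\[
u_f\geq U_M+b_-xy\geq\bigl((1-\varepsilon)b-(1+\varepsilon)\log_\Lambda N-C\bigr)xy
\]
on $Q_{M-1}$. The same estimates hold at the other three corners. By Lemma \ref{lem:criterion}, the stabilization of $f$ is recurrent whenever
\[(1-\varepsilon)b\geq(1+\varepsilon)\log_\Lambda N+C.\]

For the lower bound, let $f$ be a multiple of $\delta_\omega$. When $|z|_\infty=M$, Lemma \ref{lem:sandwich} and \eqref{eq:Gcorner} give $u_f(z)\leq b_+xy$, where $b_+=\lceil(1+\varepsilon)b\rceil$. Now $f$ vanishes on $Q_{M-1}$, so $\Delta u_f$ has no forbidden set there. Lemma \ref{lem:compare} gives $u_f\leq U_M+b_+xy$ on $Q_{M-1}$. In particular,
\[
u_f(1,1)\leq(1+\varepsilon)b-(1-\varepsilon)\log_\Lambda N+C.
\]
The stabilization of $f$ is transient whenever the right side is negative.

Letting $\varepsilon\to0$ we obtain
\[
\tcl(Q_n)=(1+o(1))\frac{n^4\log n}{\gamma\log\Lambda}.
\]
The value of $\gamma$ is given by Lemma \ref{lem:gamma} below.
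\end{proof}

\section{The Constant and the Lemniscatic Function}\label{sec:gamma}

In this section we sum the series \eqref{eq:gamma}, using the classical conformal map from a square to a half-plane.

\begin{lem}\label{lem:gamma}
We have $\gamma=\Gamma(1/4)^8/(256\pi^3)$.
\end{lem}

\begin{proof}
Let $g$ be the Dirichlet Green function of the continuum operator $-\Delta$ on $(0,1)^2$. For $z=x+iy$ and $z'=x'+iy'$ near $0$, separation of variables gives
\[
g(z,1+i-z')=\sum_{k\geq1}2(-1)^{k+1}\frac{\sin k\pi x\,\sin k\pi x'\,\sinh k\pi y\,\sinh k\pi y'}{k\pi\sinh k\pi}.
\]
This is asymptotic to $\gamma\,xyx'y'$ as $z,z'\to0$.

The Weierstrass function $\wp$ with periods $2$ and $2i$ maps the square conformally onto the lower half-plane. It satisfies
\[
\wp(z)=z^{-2}+O(z^2),\qquad \wp(1+i-z)=-\frac{\wp(1)^2}{\wp(z)},\qquad \wp(1)=\frac{\Gamma(1/4)^4}{32\pi}.
\]
With $w=\wp(z)$ and $w'=\wp(1+i-z')$, conformal invariance gives
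\[
g(z,1+i-z')=\frac1{4\pi}\log\left(1+\frac{4\Im w\,\Im w'}{|w-w'|^2}\right)\sim\frac{4\wp(1)^2}{\pi}\,xyx'y'.
\]
Hence $\gamma=4\wp(1)^2/\pi$.
\end{proof}

\end{document}
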